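\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\bx}{\mathbf{x}}

\newtheorem{dfn}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{hlfs}{Hidden Linear Function Sampling Problem}

\begin{document}
\title{Sampling advantage of shallow quantum circuits\\ over unbounded fan-in classical circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
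\maketitle

\begin{abstract}
We prove that a constant-depth quantum circuit with no input can sample a distribution that constant-depth classical circuits with unbounded fan-in ($\AC^0$) cannot. A sample consists of a random instance of the 2D Hidden Linear Function problem together with a solution. It is obtained by measuring all $n$ qubits of an explicit Clifford+T circuit that is local on a two-dimensional grid. For any fixed $\epsilon>0$ we obtain total variation distance at least $1-\exp(-n^{1-\epsilon})$ from the output of every classical circuit of depth $d$ and size at most $2^{n^{\delta/d}}$, where $\delta=\delta(\epsilon)>0$. The classical circuit may use independent random bits with arbitrary biases, as well as $n^{1-\epsilon}$ gates that compute arbitrary functions. This answers a question of Bene Watts and Parham and of Grier, Kane, Morris, Ostuni and Wu, whose separations apply to bounded fan-in circuits.
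\end{abstract}

\section{Introduction}

The simplest use of a parallel computer is to generate samples from a fixed probability distribution. A classical circuit does this by processing independent random bits. A quantum circuit does it by acting on the all-zero state and measuring every qubit. Shallow classical circuits are much better at sampling than at computing. For example, parity lies outside $\AC^0$, the class of polynomial-size constant-depth circuits with unbounded fan-in AND and OR gates. Yet a random string together with its parity can be generated in the bounded fan-in class $\NC^0$, by outputting the sums of neighboring bits on a cycle. Up to a small error, $\AC^0$ circuits can even generate a random string together with its Hamming weight~\cite{viola12}.

This makes sampling a demanding setting for proofs of quantum advantage. For search problems much is known. Bravyi, Gosset and K\"onig~\cite{BGK} showed that constant-depth quantum circuits solve the 2D Hidden Linear Function (HLF) problem, while bounded fan-in classical circuits need logarithmic depth. Later work obtained average-case separations~\cite{CSV,legall}, noise tolerance~\cite{BGKT,CKP}, and lower bounds against $\AC^0$~\cite{BKST}. Very recently, search problems have been found that defeat $\AC^0[p]$, where gates counting modulo a prime are allowed~\cite{OH,CC}. In all these results the instance is handed to the classical circuit. They do not prevent it from generating an instance and a solution together.

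Ref.~\cite{BGK} therefore asked for a separation in which there is no input. Bene Watts and Parham~\cite{BP} gave the first one, a depth lower bound $\Omega(\log\log n)$ for bounded fan-in circuits with a limited supply of random bits. Separations from $\NC^0$ circuits with unbiased random bits follow from Refs.~\cite{viola23,KOW}. The strongest result known to us is due to Grier, Kane, Morris, Ostuni and Wu~\cite{GKMOW}. They obtained distance $1-e^{-\Omega(n)}$ from all $\NC^0$ circuits with independent inputs. As they point out, their distribution can be sampled in $\AC^0$. Both Refs.~\cite{BP,GKMOW} leave open the following question:

\medskip
\noindent\textit{Can a constant-depth quantum circuit sample a distribution that no $\AC^0$ circuit can sample, even approximately?}
\medskip

We show that it can. Our distribution is over pairs $(s,z)$. Here $s$ is a uniformly random string that selects an instance of the 2D HLF problem from an explicit family, and $z$ is a solution of that instance.

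\begin{theorem*}
For every $\epsilon>0$ there exist $\delta>0$ and an explicit family of $n$-qubit Clifford+T circuits $U_n$, of constant depth and local on a 2D grid, with the following property for all large $n$. Consider a classical circuit of depth $d\ge1$ and size at most $2^{n^{\delta/d}}$ that consists of NOT gates, unbounded fan-in AND and OR gates, and at most $n^{1-\epsilon}$ gates computing arbitrary Boolean functions. Let its inputs be independent bits with arbitrary biases. Then its output has total variation distance at least
\[
1-\exp(-n^{1-\epsilon})
\]
from the distribution obtained by measuring all qubits of $U_n|0^n\rangle$. In particular, a bounded fan-in circuit that achieves a smaller distance has depth $\Omega(\log n)$.
\end{theorem*}

The lower bound holds no matter how the solution $z$ is chosen. It therefore contains the lower bound of Ref.~\cite{BGK} and, up to the constant in the size exponent, the one of Ref.~\cite{BKST}: shallow classical circuits fail to solve the 2D HLF problem even on instances that they generate themselves. The statement about bounded fan-in is also new for sampling, since the argument of Ref.~\cite{GKMOW} lets each output depend on only $O(\log^* n)$ inputs. The bound $\Omega(\log n)$ is optimal for our distribution. The number of arbitrary gates is nearly optimal, since $n$ such gates can approximate any distribution on $n$ bits. Our result is incomparable with the $\AC^0[p]$ lower bounds for search problems~\cite{OH,CC}. It is also purely asymptotic, and the constants are large.

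The main difficulty is that a sampler can vary the instance in ways that keep the answer fixed. In a GHZ-type game the answer is governed by the Hamming weight of the measurement settings, and a sampler can gain entropy by rearranging settings of known weight. We prevent this by playing many overlapping games, one for each parity check of a sparse linear code. The settings form a sparse random string, and we show that two typical strings which differ in few places always differ in the parity of some check. Hence a sampler that generates much entropy by local changes must vary the parity of some game in many independent ways. This leads to a GHZ contradiction.

Several ingredients come from earlier work. The individual games are versions of the Relaxed Parity Halving Problem of Bene Watts, Kothari, Schaeffer and Tal~\cite{BKST}, which builds on Refs.~\cite{ghz,mermin}. From Ref.~\cite{BKST} we also take the relation of these games to the HLF problem, the expansion of the winning condition along paths of a tree, the use of a Tur\'an-type argument, and a switching lemma. Ref.~\cite{GKMOW} first applied these games, with biased settings, to sampling. The use of hypercontractivity against $\AC^0$ samplers is due to Lovett and Viola~\cite{LV}, and its combination with random restrictions to Viola~\cite{viola14}. Other distributions that are hard for $\AC^0$ appear in Refs.~\cite{BIL,viola20}, but shallow quantum circuits are not known to sample them. Our parity check matrix is that of Kautz and Singleton~\cite{KS}. We also mention a sampling separation from diffusion language models~\cite{ADKS}. Its hard distribution is a product of even-parity distributions, which can be sampled in $\NC^0$.

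Section~\ref{sec:prelim} fixes the circuit models and states the tools we use. In Section~\ref{sec:hlf} we define the sampling problem and solve it with a shallow quantum circuit. The classical lower bound is proved in Section~\ref{sec:lower}, and Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and $|x|$ is the Hamming weight of $x$. We identify a bit string with its support when convenient.

\paragraph{Quantum circuits} We use the gates $H$, $T=\mathrm{diag}(1,e^{i\pi/4})$, $S=T^2$ and $CZ$. The three-qubit gate $CCZ$ is an exact product of $O(1)$ such gates~\cite{amy}. As in Ref.~\cite{BGK}, a circuit is local on a 2D grid if every site holds $O(1)$ qubits and every two-qubit gate acts within one site or on two adjacent sites.

\paragraph{Classical circuits} Our circuits consist of NOT gates, AND and OR gates, and \emph{oracle gates}. An oracle gate computes an arbitrary Boolean function with a one-bit output, and different oracle gates may compute different functions. Fan-in and fan-out are unbounded. The size is the total number of inputs, gates and outputs. The depth is the largest number of AND and OR gates on a path. A \emph{sampler} is a circuit whose input $r$, called the seed, consists of independent bits with arbitrary biases.

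\begin{dfn}
Let $F$ be a map between bit strings. The lightcone of an input bit $r_j$ is the set of output bits that depend on $r_j$. We call $F$ $\ell$-local if each output bit depends on at most $\ell$ input bits.
\end{dfn}

\paragraph{Probability} The overlap of two distributions is $\ov(\mu,\pi)=\sum_\omega\min\{\mu(\omega),\pi(\omega)\}$. It equals one minus their total variation distance. For any event $E$ we have
\begin{equation}\label{eq:test}
\ov(\mu,\pi)\le\mu(E)+1-\pi(E).
\end{equation}
We need the minimum distance of Reed--Muller codes and the bounded differences inequality.

\begin{fact}[\cite{odonnell}]\label{fact:RM}
A nonzero Boolean function of degree at most $k$ over $\FF_2$ equals $1$ on at least a fraction $2^{-k}$ of its inputs.
\end{fact}

\begin{fact}[\cite{mcdiarmid}]\label{fact:McD}
Let $B$ be a real function of independent bits such that flipping bit $j$ changes $B$ by at most $\lambda_j$. For $u>0$, each of the events $B\ge\EE B+u$ and $B\le\EE B-u$ has probability at most $\exp(-2u^2/\sum_j\lambda_j^2)$.
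\end{fact}

\paragraph{Random restrictions} A $p$-random restriction $\rho$ leaves each input bit free with probability $p$ and otherwise fixes it to a uniformly random value, independently for different bits. Filling in the free bits uniformly gives a uniformly random input $r$. The next statement is the multi-output switching lemma of Ref.~\cite{BKST}, which refines results of H{\aa}stad~\cite{hastad} and Rossman~\cite{rossman}. See also Theorem~5.20 of Ref.~\cite{GK}.

\begin{fact}[\cite{BKST}]\label{fact:switch}
There is a constant $C_0$ with the following property. Consider a circuit without oracle gates that has depth at most $d$, size at most $M$, and $m$ outputs. Let $k,\tau\ge1$ be integers, and let $\rho$ be a $p$-random restriction with\footnote{The lemma is usually stated for one value of $p$, of the form $m^{-1/k}/O(\log M)^{d-1}$. Lowering $p$ amounts to a further restriction, which preserves the conclusion.}
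\[
p\le m^{-1/k}(C_0\log M)^{-d}.
\]
With probability at least $1-M2^{-\tau}$ there is a decision tree of depth at most $2\tau$ on the free bits such that, at each of its leaves, every output bit is computed by a decision tree of depth at most $k$. In particular, the map computed at each leaf is $2^k$-local.
\end{fact}

\begin{fact}\label{fact:hyper}
Let $\mathcal{A}$ be a set of inputs of density $\alpha$, and let $\rho$ be a $p$-random restriction. Then $\EE_\rho\big[\Pr[r\in\mathcal{A}\mid\rho]^2\big]\le\alpha^{1+p/2}$.
\end{fact}
Indeed, the left side is the probability that two independent completions of $\rho$ both lie in $\mathcal{A}$. These are uniform strings with correlation $1-p$. By the small-set expansion theorem (Section~9.5 of Ref.~\cite{odonnell}) this probability is at most $\alpha^{2/(2-p)}\le\alpha^{1+p/2}$.

\section{Sampling hidden linear functions}\label{sec:hlf}

We first recall the problem of Ref.~\cite{BGK}. An instance consists of a graph with adjacency matrix $A$ and a bit $b_j$ for each node $j$. These define a $\ZZ_4$-valued function of a binary vector $\xi$,
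\[
q(\xi)=2\sum_{j<k}A_{jk}\xi_j\xi_k+\sum_jb_j\xi_j \pmod 4 .
\]
Let $\calL_q$ be the set of all $\xi$ such that $q(\xi\oplus\zeta)=q(\xi)+q(\zeta)$ for every $\zeta$. A \emph{solution} is a binary vector $z$ with $q(\xi)=2z^T\xi \pmod 4$ for all $\xi\in\calL_q$. In the 2D HLF problem the graph is a subgraph of a square grid. Expanding $q$ term by term gives
$q(\xi\oplus\zeta)-q(\xi)-q(\zeta)=2\zeta^T(A+\mathrm{diag}(b))\xi \pmod 4$. Therefore
\begin{equation}\label{eq:kernel}
\calL_q=\ker\,(A+\mathrm{diag}(b))\qquad\text{over }\FF_2 .
\end{equation}

Our instances depend on a power of two $Q$. Throughout the paper we set
\begin{equation}\label{eq:params}
Q=2^\kappa,\qquad t=10^4,\qquad \Delta=Q^{1/(8t)},\qquad R=Q^a,
\end{equation}
where $a\ge50$ is a fixed even integer. We always assume that $Q$ is sufficiently large in terms of the fixed constants. An instance consists of $R$ disjoint \emph{cells}, and we now describe one cell.

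\paragraph{The checks} Let $\calP$ be the set of the $Q^{12}$ polynomials of degree at most $11$ over the field $\FF_Q$. Fix a set $J\subseteq\FF_Q$ of $t$ points. A \emph{check} is a pair $c=(\alpha,\beta)\in J\times\FF_Q$, so there are $tQ$ checks. Define
\begin{equation}\label{eq:syndrome}
\calP_c=\{f\in\calP: f(\alpha)=\beta\},\qquad
\sigma_c(x)=\bigoplus_{f\in\calP_c}x_f\quad\text{for }x\in\{0,1\}^{\calP}.
\end{equation}
Each set $\calP_c$ has $Q^{11}$ elements, and each polynomial belongs to $t$ of these sets. We call the list $\sigma(x)$ of all $\sigma_c(x)$ the syndrome of $x$.

\paragraph{The trees} Take a rectangular grid with $Q+Q^6$ columns. Its rows are divided into $Q^6$ bands, each made of $Q+\kappa$ consecutive rows. Number the field elements $1,\ldots,Q$. Assign to every $f\in\calP$ a different pair consisting of a band and one of the last $Q^6$ columns. For each check $c=(\alpha,\beta)$ let $\Gamma_c$ be the union of the following paths, shown in Fig.~\ref{fig:tree}.
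\begin{itemize}
\item The \emph{spine} is the whole of column $\beta$. Its top vertex is the root.
\item Every band has a \emph{tooth}, which runs along row $\beta$ of the band from the spine to the last column.
\item Every $f\in\calP_c$ has a \emph{stub}. It lies in the band and column of $f$, and runs from the tooth down to the last row of the band. Its lower end is the \emph{terminal} of $f$. Its last $\kappa$ edges are called \emph{switches}.
\end{itemize}
This is a tree of degree at most three. The spine has at most $2Q^7$ vertices, the teeth have at most $2Q^{12}$ in total, and so do the stubs. Let $\gamma_{c,f}$ be the set of edges on the path from the root to the terminal of $f$. This path uses the spine, one tooth and one stub. Thus
\begin{equation}\label{eq:treesize}
|V(\Gamma_c)|\le5Q^{12},\qquad |\gamma_{c,f}|\le3Q^7 .
\end{equation}
We regard different trees as disjoint graphs, although their drawings overlap.

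\begin{figure}
\centering
\begin{tikzpicture}[scale=0.75]
\draw[gray] (0,0) rectangle (10,6);
\draw[gray] (0,2)--(10,2) (0,4)--(10,4) (2,0)--(2,6);
\draw[very thick] (1,6)--(1,0);
\foreach \y in {1.5,3.5,5.5} {\draw[very thick] (1,\y)--(10,\y);}
\foreach \x/\y in {3/4,7/4,5/2,9/2,4/0,8/0}{
 \draw[very thick] (\x,\y+1.5)--(\x,\y+0.9);
 \draw[very thick,dotted] (\x,\y+0.9)--(\x,\y+0.2);
 \fill (\x,\y+0.2) circle (3.5pt);}
\node[above] at (1,6){root};
\node[below] at (1,0){spine};
\node[right] at (10,5.5){tooth};
\node[right] at (7,4.9){stub};
\draw[|<->|] (-0.4,2)--(-0.4,4);
\node[left] at (-0.5,3){$Q+\kappa$};
\end{tikzpicture}
\caption{A schematic view of one tree $\Gamma_c$, with three bands. Dotted segments are the switches and dots are the terminals.}\label{fig:tree}
\end{figure}

\paragraph{The instance} Each polynomial $f$ owns $\kappa$ bits $s_{f,1},\ldots,s_{f,\kappa}$, called coins. In each of the $t$ trees that contain a stub of $f$, the $j$th switch of that stub is \emph{on} iff $s_{f,j}=1$. Edges that are not switches are always on. The graph of our HLF instance has a node for every vertex $v$ and a node for every edge $e$ of every tree. We set
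\[
A_{ve}=A_{ev}=1\ \text{ iff $e$ is on and $v$ is an endpoint of $e$},\qquad
b_v=1\ \text{ iff $v$ is a terminal}.
\]
All other entries of $A$ and $b$ vanish. Take $R$ copies of this cell, each with its own coins. We write $s$ for the string of all coins and $q_s$ for the resulting quadratic form.

Up to isolated nodes with $b_j=0$, every $q_s$ is an instance of the 2D HLF problem on a grid with $RQ^{16}$ sites. To see this, draw each tree at twice its scale, with the node of each edge at its midpoint. The drawing fits in a square of side $4Q^7$, so the $tQ$ trees of a cell fit side by side in a square of side $Q^8$. Each input bit of this instance is a constant or a coin. A solution of it restricts to a solution of $q_s$.

\begin{mdframed}
\begin{hlfs}
There is no input. The goal is to generate a pair $(s,z)$ such that $s$ is uniformly distributed and $z$ is a solution of $q_s$. Any distribution with these two properties is called admissible.
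\end{hlfs}
\end{mdframed}

\begin{theorem}\label{thm:quantum}
There is a Clifford+T circuit on at most $RQ^{14}$ qubits, local on a 2D grid and of depth bounded by an absolute constant, such that applying it to the all-zero state and measuring all qubits gives an admissible distribution. It can be constructed in polynomial time.
\end{theorem}
\begin{proof}
We run the algorithm of Ref.~\cite{BGK} on a superposition of instances. There is one qubit for each coin and each node, which makes at most $\kappa Q^{12}+10tQ^{13}\le Q^{14}$ qubits per cell. First apply $H$ to all qubits. For each edge $e$ and each endpoint $v$ of $e$ apply $CZ_{ve}$, with the appropriate coin as an extra control if $e$ is a switch. Apply $S$ to all terminals. Finally apply $H$ to all qubits except the coins.

After the first layer the coins act only as controls, so their measured value $s$ is uniform. Given $s$, the amplitude of an outcome $z$ is proportional to $\sum_\zeta i^{q_s(\zeta)}(-1)^{z^T\zeta}$. For $\xi\in\calL_{q_s}$ the substitution $\zeta\to\zeta\oplus\xi$ shows that this sum equals itself times $i^{q_s(\xi)}(-1)^{z^T\xi}$. Hence it vanishes unless $z$ is a solution.

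The gates between the two Hadamard layers commute, act on at most three qubits, and touch each qubit at most $2t$ times. A greedy coloring arranges them in $O(t)$ layers.

To make the circuit local we use the overlapping drawing of the trees. Put the qubit of a vertex at its site. Put the qubit of an edge at its upper or left endpoint. The $t$ switches controlled by a coin are drawn on the same grid edge, and we put the coin at its upper endpoint. Then every gate acts on one site or two adjacent sites. For fixed $\alpha$, a site lies in at most two trees $\Gamma_{(\alpha,\beta)}$. Indeed, a tooth through the site determines $\beta$ by its row, a spine determines $\beta$ by its column, and a stub determines $f$ and hence $\beta=f(\alpha)$. Spines and stubs use different columns. Each tree puts at most three qubits on a site, so a site holds at most $6t+1$ qubits. The cells are placed in a $\sqrt R\times\sqrt R$ array.
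\end{proof}

Our main result is that shallow classical circuits are far from every admissible distribution.

\begin{theorem}\label{thm:lower}
Fix $a$ and let $Q$ be sufficiently large. Let $\calC$ be a sampler for pairs $(s,z)$ that has size $M$, depth at most $d$ with $d\ge1$, and at most $RQ^{-45}$ oracle gates. Suppose that
\begin{equation}\label{eq:sizebound}
(\log M)^d\le\Delta^{1/32}.
\end{equation}
Then the output distribution of $\calC$ has overlap at most $\exp(-RQ^{-45})$ with every admissible distribution.
\end{theorem}

Let us deduce the theorem in the introduction. Choose $a\ge62/\epsilon$ and $\delta=1/(256t(a+17))$. Given a large $n$, take the largest $Q$ with $Q^{a+16}\le n$, so that $n\le Q^{a+17}$. Let $U_n$ be the circuit of Theorem~\ref{thm:quantum} padded with idle qubits. We have $RQ^{-45}\ge n^{1-\epsilon}$ and $n^\delta\le\Delta^{1/32}$. Discarding the idle outputs cannot increase the distance, so Theorem~\ref{thm:lower} gives the claim. Next, a circuit with fan-in $K$ and depth $D$ computes a $K^D$-local map. Writing each output as a DNF gives depth two and size $n2^{O(K^D)}$. This is at most $2^{n^{\delta/2}}$ if $K^D\le n^{\delta/3}$, so a smaller distance requires $D>\delta\log n/(3\log K)$.

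Theorem~\ref{thm:lower} also yields a lower bound for the search problem. Suppose that a circuit of size $M/2$, with the same limits on depth and oracle gates, solves the 2D HLF instance $q_s$ with probability $P$ when $s$ is uniform. It may use a random string with any distribution independent of $s$, and we fix the best value of this string. Outputting $s$ along with the answer gives a sampler of size at most $M$. Correcting its wrong answers gives an admissible distribution with which it has overlap at least $P$. Hence $P\le\exp(-n^{1-\epsilon})$ on a grid with $n$ sites.

\section{Nonlocality limits the entropy of classical samplers}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The form of the GHZ argument~\cite{ghz,mermin} that we need is the following observation about $\ZZ_4$:
\begin{equation}\label{eq:ghz}
\theta_1,\theta_2,\theta_3\text{ odd}\quad\Longrightarrow\quad
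\{\theta_0+u_1\theta_1+u_2\theta_2+u_3\theta_3 : u\in\{0,1\}^3\}=\ZZ_4 .
\end{equation}
It holds because each set $\{0,\theta_j\}$ consists of two consecutive residues, so the sum of three such sets consists of four.

In Section~\ref{sec:records} we attach to each check a sum modulo four that never equals $2$ on a solved instance. In Section~\ref{sec:local} we use Eq.~\eqref{eq:ghz} to show that a local map can respect these constraints only if its output has little entropy. In Section~\ref{sec:proof} we apply a random restriction, which makes a shallow circuit local while retaining more entropy than this.

\subsection{Records of solved instances}\label{sec:records}

Consider one cell and an arbitrary pair $(s,z)$. Define
\begin{equation}\label{eq:x}
x_f=s_{f,1}s_{f,2}\cdots s_{f,\kappa},\qquad f\in\calP.
\end{equation}
If $s$ is uniform, these bits are independent and each equals $1$ with probability $1/Q$. Let $K_c$ be the set of vertices of $\Gamma_c$ that are joined to the root by edges that are on. The terminal of $f\in\calP_c$ belongs to $K_c$ iff $x_f=1$. For $v\in V(\Gamma_c)$, $f\in\calP_c$ and $e\in\gamma_{c,f}$ define
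\begin{equation}\label{eq:y}
y_{c,v}=z_v\cdot[v\in K_c],\qquad y_{c,f,e}=x_fz_e .
\end{equation}
Here $[\cdot]$ is the indicator of a statement. We call $(x,y)$ the \emph{record} of the cell. Every bit of the record is an AND of some bits of $(s,z)$. For each check set
\begin{equation}\label{eq:g}
g_c=\sum_{f\in\calP_c}x_f+2\sum_{v\in V(\Gamma_c)}y_{c,v}+2\sum_{f\in\calP_c}\ \sum_{e\in\gamma_{c,f}}y_{c,f,e}\pmod4 .
\end{equation}
Note that $g_c=\sigma_c(x)\pmod2$. By Eq.~\eqref{eq:treesize}, $g_c$ has at most $4Q^{18}$ summands. A record has at most $4tQ^{19}\le Q^{20}$ bits.

\begin{lemma}\label{lem:g}
If $z$ is a solution of $q_s$, then $g_c\ne2$ for every check of every cell.
\end{lemma}
\begin{proof}
Let $w=\sum_{f\in\calP_c}x_f$ be the number of terminals in $K_c$. If $w$ is odd, so is $g_c$. Suppose $w$ is even. Define a vector $\xi$ supported on the nodes of $\Gamma_c$ by
\[
\xi_v=[v\in K_c],\qquad \xi_e=\bigoplus_{f\in\calP_c}x_f\,[e\in\gamma_{c,f}] .
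\]
We check that $\xi$ satisfies Eq.~\eqref{eq:kernel}. The row of an edge that is off is zero. The row of an edge $\{u,v\}$ that is on gives $\xi_u\oplus\xi_v=0$. Now consider the row of a vertex $v$. All edges of a path $\gamma_{c,f}$ with $x_f=1$ are on. Hence $\sum_eA_{ve}\xi_e$ has the parity of the number of these paths that have $v$ as an endpoint. This number is $w$ at the root, one at a terminal in $K_c$, and zero elsewhere. In each case its parity is $b_v\xi_v$. Thus $\xi\in\calL_{q_s}$.

An edge $e=\{u,v\}$ that is on contributes $2\xi_e(\xi_u+\xi_v)=0\pmod4$ to $q_s(\xi)$, so $q_s(\xi)=w$. By Eqs.~(\ref{eq:y},\ref{eq:g}) we have $g_c=w+2z^T\xi$. Since $z$ is a solution, this equals $2w=0\pmod4$.
\end{proof}

Next we identify a property of $x$ that holds with high probability. A \emph{codeword} is a string $u\in\{0,1\}^\calP$ with $\sigma(u)=0$. There are codewords of constant weight, but a sparse random string is unlikely to contain half of one.

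\begin{dfn}
A string $x\in\{0,1\}^\calP$ is typical if $|x|\le2Q^{11}$ and $|x\cap u|<|u|/2$ for every codeword $u$ with $0<|u|\le\Delta$. A record $(x,y)$ is good if $x$ is typical and $g_c\ne2$ for all checks $c$. Otherwise it is bad.
\end{dfn}

\begin{lemma}\label{lem:typical}
(a) If $x,x'$ are typical and $0<|x\oplus x'|\le\Delta$, then $\sigma(x)\ne\sigma(x')$.

(b) If the bits $x_f$ are independent with mean $1/Q$, then $x$ is typical with probability at least $1-Q^{-3}$.
\end{lemma}
\begin{proof}
For (a), suppose the syndromes agree. Then $u=x\oplus x'$ is a codeword contained in $x\cup x'$. One of $x,x'$ contains at least half of $u$, a contradiction.

For (b) we use the following count, proved in Appendix~\ref{app:count}.
\begin{claim}\label{claim:count}
Every nonzero codeword has weight greater than $900$. The number of codewords of weight $w$ is at most $w^{tw}Q^{w/8}$.
\end{claim}
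For $w\le\Delta$ we have $w^t\le Q^{1/8}$, so there are at most $Q^{w/4}$ codewords of weight $w$. The string $x$ contains at least half of a given one with probability at most $2^wQ^{-w/2}$. The weight $|x|$ has mean $Q^{11}$ and variance at most $Q^{11}$. By Chebyshev's inequality and the union bound, $x$ fails to be typical with probability at most
\[
Q^{-11}+\sum_{w>900}(2Q^{-1/4})^w\le Q^{-3}. \qedhere
\]
\end{proof}

\subsection{Local maps generate few good records}\label{sec:local}

In this subsection $\ell\ge1$ is a fixed integer, $Q$ is large in terms of $\ell$, and the seed $r$ is a uniformly random string of any length. A record now means any assignment to the variables $(x,y)$. It need not come from a pair $(s,z)$.

\begin{lemma}\label{lem:cell}
Suppose an $\ell$-local map $r\mapsto(x,y)$ outputs the record of one cell, and that this record is bad with probability less than $2^{-3\ell}$. Then the string $x$ depends on at most $\ell\,2^{\ell+3}Q^{11}/\Delta$ seed bits.
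\end{lemma}
\begin{proof}
We first show that $g_c(r)\ne2$ for every check $c$ and \emph{every} seed $r$. The second lowest binary digit of an integer $w\ge0$ is $\binom w2\bmod2$. Hence
\begin{equation}\label{eq:indicator}
[g_c=2]=\big(1\oplus\sigma_c(x)\big)\cdot\Big(\bigoplus_{\{f,f'\}\subseteq\calP_c}x_fx_{f'}\ \oplus\ \bigoplus_vy_{c,v}\ \oplus\ \bigoplus_{f,e}y_{c,f,e}\Big),
\end{equation}
where the first sum runs over pairs of distinct polynomials. Each record bit has degree at most $\ell$ in $r$, so Eq.~\eqref{eq:indicator} has degree at most $3\ell$. It equals $1$ with probability less than $2^{-3\ell}$. By Fact~\ref{fact:RM} it vanishes identically.

\begin{claim}\label{claim:check}
For each check $c$, the function $\sigma_c(x(r))$ depends on at most $\ell\,2^{\ell+2}Q^9$ seed bits.
\end{claim}
\begin{proof}
Suppose it depends on $\nu$ bits. Write $r^{(j)}$ for $r$ with bit $j$ flipped. For each of these $\nu$ bits, $\sigma_c(x(r))\oplus\sigma_c(x(r^{(j)}))$ is a nonzero function of degree at most $\ell$. By Fact~\ref{fact:RM} and averaging, there are a seed $r_*$ and a set $I$ of at least $2^{-\ell}\nu$ seed bits such that
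\[
\theta_j=g_c(r_*^{(j)})-g_c(r_*)\quad\text{is odd for all }j\in I .
\]
Form a graph on $I$ by joining two bits if some summand of $g_c$ depends on both. It has at most $4Q^{18}\binom\ell2\le2\ell^2Q^{18}$ edges.

Suppose $j_1,j_2,j_3\in I$ are pairwise nonadjacent. Then each summand of $g_c$ depends on at most one of them. Flipping any subset of these three bits in $r_*$ therefore changes $g_c$ by the sum of the corresponding $\theta_j$. By Eq.~\eqref{eq:ghz} some subset gives $g_c=2$, which we have excluded.

So the complement of our graph has no triangle, and by Mantel's theorem it has at most $|I|^2/4$ edges. This gives
\[
\frac{|I|(|I|-2)}4=\binom{|I|}2-\frac{|I|^2}4\le2\ell^2Q^{18}.
\]
Thus $|I|\le3\ell Q^9+2\le4\ell Q^9$, and $\nu\le2^\ell|I|$ obeys the stated bound.
\end{proof}

Call a seed bit \emph{wide} if its lightcone contains more than $\Delta$ of the bits $x_f$, and \emph{narrow} if it contains at least one and at most $\Delta$ of them. We must count the bits of both kinds.

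A bit $x_f$ that is not constant equals $1$ with probability at least $2^{-\ell}$. So with probability at least $2^{-\ell}-2^{-3\ell}\ge2^{-\ell-1}$ it equals $1$ and $x$ is typical. Typical strings have weight at most $2Q^{11}$. Summing over $f$, we find that at most $2^{\ell+2}Q^{11}$ bits $x_f$ are not constant. Each of them lies in at most $\ell$ lightcones. Hence there are at most $\ell\,2^{\ell+2}Q^{11}/\Delta$ wide bits.

Now let $j$ be narrow. We have $x(r)\ne x(r^{(j)})$ with probability at least $2^{-\ell}$. The probability that one of these two strings is not typical is less than $2\cdot2^{-3\ell}\le2^{-\ell}$. So for some $r$ they are distinct and both typical. They differ in at most $\Delta$ places, and by Lemma~\ref{lem:typical}(a) their syndromes differ. Thus some $\sigma_c(x(r))$ depends on bit $j$. By Claim~\ref{claim:check} there are at most $tQ\cdot\ell\,2^{\ell+2}Q^9$ narrow bits. Since $t\Delta\le Q$, adding the two counts proves the lemma.
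\end{proof}

We now consider all $R$ cells together. Write $\bx$ for the concatenation of their strings $x$. A list of $R$ records is \emph{acceptable} if at most $R/Q^2$ of them are bad. Set
\[
h=RQ^{11}.
\]

\begin{lemma}\label{lem:many}
Suppose an $\ell$-local map outputs a list of $R$ records. Then there is a set $\calX$ with $|\calX|\le2^{\ell2^{\ell+4}h/\Delta}$ such that
\[
\Pr[\text{the list is acceptable and }\bx\notin\calX]\le\exp\Big(-\frac{2R}{\ell Q^{44}}\Big).
\]
\end{lemma}
\begin{proof}
Let $\lambda_j$ be the size of the lightcone of seed bit $j$. There are at most $RQ^{20}$ outputs, so $\sum_j\lambda_j\le\ell RQ^{20}$. Hence at most $\ell R$ seed bits have $\lambda_j>Q^{20}$. Fix any assignment to these bits. The map remains $\ell$-local, and the remaining bits satisfy $\sum_j\lambda_j^2\le\ell RQ^{40}$. Call a cell \emph{unreliable} if, under this assignment, its record is bad with probability at least $2^{-3\ell}$.

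Suppose first that more than $2^{3\ell+1}R/Q^2$ cells are unreliable. Then the number $B$ of bad records has mean at least $2R/Q^2$. Flipping bit $j$ changes $B$ by at most $\lambda_j$. By Fact~\ref{fact:McD}, the list is acceptable with probability at most
\[
\exp\Big(-\frac{2(R/Q^2)^2}{\ell RQ^{40}}\Big)=\exp\Big(-\frac{2R}{\ell Q^{44}}\Big).
\]

Suppose instead that at most $2^{3\ell+1}R/Q^2$ cells are unreliable. Each of them contributes $Q^{12}$ bits to $\bx$, and Lemma~\ref{lem:cell} applies to every other cell. The logarithm of the number of values taken by $\bx$ is then at most
\[
2^{3\ell+1}RQ^{10}+\ell\,2^{\ell+3}h/\Delta .
\]

Let $\calX$ be the set of all values taken by $\bx$ under assignments of the second kind. There are at most $2^{\ell R}$ assignments, and $\ell R+2^{3\ell+1}RQ^{10}\le h/\Delta$ for large $Q$. This gives the bound on $|\calX|$. The probability bound follows by averaging over assignments.
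\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:proof}

\begin{proof}
Let $\pi$ be an admissible distribution. We begin by simplifying the sampler $\calC$.

It suffices to prove the bound $\exp(-2RQ^{-45})$ for samplers without oracle gates. Indeed, replace the oracle gates by constants in all possible ways. This gives at most $2^{RQ^{-45}}$ samplers, and on every seed one of them agrees with $\calC$. So the output distribution of $\calC$ is bounded pointwise by the sum of their output distributions. Its overlap with $\pi$ is then at most the sum of their overlaps.

Next we make the seed uniform. Let $L=R+\lceil\log M\rceil$. Replace each biased seed bit by the result of comparing a fresh uniform $L$-bit integer with a suitable constant. This is a DNF with at most $L$ terms, and it reproduces the bias to within $2^{-L}$. The output distribution, and hence the overlap, changes by at most $M2^{-L}\le2^{-R}$.

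Finally we append a layer of AND gates that computes the records of all cells, see Eqs.~(\ref{eq:x},\ref{eq:y}). Call the resulting circuit $F$. It has $m\le Q^{a+20}$ outputs and depth at most $d+3$. Since size includes outputs we have $M\ge Q$, so $F$ has size at most $M'=M^{a+21}$.

Let $\mu(\bx)$ be the probability that $F$ outputs the string $\bx$. Call $\bx$ \emph{light} if $\mu(\bx)\le2^{-h/2}$. We shall apply Eq.~\eqref{eq:test} to the event
\[
E=\{\text{the list of records is acceptable and $\bx$ is light}\}.
\]

\begin{claim}\label{claim:target}
$1-\pi(E)\le\exp(-R/(2Q^4))+2^{-h/2}$.
\end{claim}
\begin{proof}
Under $\pi$ the $RQ^{12}$ bits of $\bx$ are independent with mean $1/Q$. By Lemma~\ref{lem:g} a record is bad only if its string $x$ is not typical. By Lemma~\ref{lem:typical}(b) this happens with probability at most $Q^{-3}\le1/(2Q^2)$, independently in each cell. Fact~\ref{fact:McD} with $u=R/(2Q^2)$ gives the first term. Every value of $\bx$ has probability at most $(1-1/Q)^{RQ^{12}}\le2^{-h}$ under $\pi$, and at most $2^{h/2}$ values are not light. This gives the second term.
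\end{proof}

Set
\[
p=\Delta^{-1/2},\qquad k=32t(a+20),\qquad \ell=2^k .
\]
Note that $k$ and $\ell$ do not depend on $Q$, $d$ or $M$.

\begin{claim}\label{claim:sampler}
The output of $F$ lies in $E$ with probability at most
\[
2^{-R/2}+\exp\Big(-\frac{2R}{\ell Q^{44}}\Big)+2^{-ph/16}.
\]
\end{claim}
\begin{proof}
The choice of $k$ gives $m^{1/k}\le\Delta^{1/4}$. For large $Q$ we have $C_0\log M'\le(\log M)^2$. Using $d\ge1$ and Eq.~\eqref{eq:sizebound} we get
\[
(C_0\log M')^{d+3}\le(\log M)^{8d}\le\Delta^{1/4}.
\]
So Fact~\ref{fact:switch} applies to $F$ with our $p$ and $k$, and with $\tau=R$. Generate the seed by drawing a $p$-random restriction $\rho$ and then filling in the free bits. Call $\rho$ \emph{successful} if the decision tree of Fact~\ref{fact:switch} exists. It fails to be successful with probability at most $M'2^{-R}\le2^{-R/2}$.

Fix a successful $\rho$. Conditioned on any leaf of the tree, the remaining seed bits are uniform and $F$ is $\ell$-local. Apply Lemma~\ref{lem:many} at each leaf, and let $\calX_\rho$ be the union of the resulting sets. There are at most $2^{2R}$ leaves, so for large $Q$ we have
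\begin{equation}\label{eq:Xrho}
|\calX_\rho|\le2^{2R+\ell2^{\ell+4}h/\Delta}\le2^{ph/8}.
\end{equation}
Conditioned on $\rho$, the probability that the list is acceptable and $\bx\notin\calX_\rho$ is at most $\exp(-2R/(\ell Q^{44}))$. For unsuccessful $\rho$ put $\calX_\rho=\emptyset$.

It remains to bound the probability that $\bx$ is light and lies in $\calX_\rho$. Let $\mu_\rho$ be the distribution of $\bx$ conditioned on $\rho$. Applying Fact~\ref{fact:hyper} to the preimage of each light string gives
\[
\EE_\rho\sum_{\bx\text{ light}}\mu_\rho(\bx)^2\le\sum_{\bx\text{ light}}\mu(\bx)^{1+p/2}\le2^{-ph/4}.
\]
By the Cauchy--Schwarz inequality and Eq.~\eqref{eq:Xrho},
\[
\EE_\rho\sum_{\substack{\bx\in\calX_\rho\\ \bx\text{ light}}}\mu_\rho(\bx)
\le\Big(\EE_\rho|\calX_\rho|\Big)^{1/2}\Big(\EE_\rho\sum_{\bx\text{ light}}\mu_\rho(\bx)^2\Big)^{1/2}\le2^{-ph/16}.
\]
The three events that we have bounded cover $E$.
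\end{proof}

By Eq.~\eqref{eq:test}, the overlap is at most the sum of the five terms in Claims~\ref{claim:target} and~\ref{claim:sampler} and the error $2^{-R}$ from rounding the biases. Each of these six terms is at most $\exp(-2R/(\ell Q^{44}))$. Since $R\ge Q^{50}$ and $\ell$ is a constant, their sum is at most $\exp(-2RQ^{-45})$ for large $Q$, as required.
\end{proof}

\section{Conclusions and open problems}\label{sec:conc}

Measuring a fixed state prepared by a constant-depth circuit in two dimensions can produce a distribution that is almost disjoint from the output of every $\AC^0$ sampler. We end with some questions.

Our distribution can be sampled exactly in $\AC^0[2]$, and hence in logarithmic depth with bounded fan-in, see Appendix~\ref{app:upper}. Is there a shallow quantum circuit whose output distribution defeats $\AC^0[2]$? This would be the sampling analogue of Refs.~\cite{OH,CC}. Theorem~\ref{thm:lower} handles only $n^{1-\epsilon}$ parity gates.

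Can the separation survive noise of constant strength? The fault-tolerant constructions for search problems~\cite{BGKT,CKP} start from a noiseless classical input, whereas here the coins would be noisy too. Can it be achieved in one dimension, or by a translation-invariant circuit? It would also be interesting to match the depth seven and the distance $1-e^{-\Omega(n)}$ that Ref.~\cite{GKMOW} achieves against $\NC^0$.

\appendix
\section{Proof of Claim~\ref{claim:count}}\label{app:count}

\begin{proof}
List the support of a codeword of weight $w\ge1$ as $f_1,\ldots,f_w$. Each set $\calP_c$ contains an even number of these polynomials. So for every index $i$ and every $\alpha\in J$ we can choose an index $\phi(i,\alpha)\ne i$ with
\begin{equation}\label{eq:partner}
f_i(\alpha)=f_{\phi(i,\alpha)}(\alpha).
\end{equation}
Two distinct polynomials in $\calP$ agree on at most $11$ points. For fixed $i$, the function $\phi(i,\cdot)$ therefore takes at least $t/11>900$ distinct values. In particular $w>900$.

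There are at most $w^{tw}$ maps $\phi$. Fix one that arises from a codeword. It suffices to show that Eq.~\eqref{eq:partner} has at most $Q^{w/8}$ solutions $(f_1,\ldots,f_w)\in\calP^w$.

For each $i$ select exactly $900$ distinct values of $\phi(i,\cdot)$ and call them the partners of $i$. Distinct partners come from distinct points $\alpha$. Given an ordering of the indices, let $e_i$ be the number of partners of $i$ that precede $i$. Choose the polynomials in this order. When we reach $f_i$, Eq.~\eqref{eq:partner} prescribes its values at $e_i$ distinct points. This leaves at most $Q^{\max\{12-e_i,0\}}$ choices. Hence the number of solutions is at most $Q^D$, where
\[
D=\sum_{i=1}^w\max\{12-e_i,0\}.
\]
This holds for every ordering. For a uniformly random ordering each $e_i$ is uniform on $\{0,1,\ldots,900\}$, so
\[
\EE D=w\cdot\frac{1+2+\cdots+12}{901}=\frac{78w}{901}<\frac w8 .
\]
Some ordering therefore has $D<w/8$.
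\end{proof}

\section{A classical sampler with parity gates}\label{app:upper}

Here we show that a polynomial-size constant-depth circuit with AND, OR, NOT and parity gates samples the distribution of Theorem~\ref{thm:quantum} exactly. Replacing its gates by binary trees gives bounded fan-in and depth $O(\log n)$.

Given $s$, the quantum circuit outputs a uniformly random solution of $q_s$, by Lemma~2 of Ref.~\cite{BGK}. Delete the switches that are off and consider the components of the remaining forest. By Eq.~\eqref{eq:kernel}, a vector $\xi$ lies in $\calL_{q_s}$ iff two conditions hold. First, $\xi_v$ is constant on the vertices of each component. Second, the remaining edges with $\xi_e=1$ have odd degree exactly at the terminals with $\xi_v=1$. In a tree, an edge set with prescribed odd-degree vertices exists iff their number is even, and it is then unique. So $\calL_{q_s}$ has a basis with one vector for each deleted switch and one for each component with an even number of terminals.

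Since $q_s$ is additive on $\calL_{q_s}$, a string $z$ is a solution iff it satisfies one equation per basis vector. For a deleted switch the equation is $z_e=0$. For the component of a root it is $g_c\ne2$. Every other component is a segment of a stub. It gives no equation if it contains the terminal, and otherwise it requires the bits $z_v$ on its vertices to have even parity.

To sample, draw $s$ and $z$ uniformly and set $z_e=0$ on the deleted switches. In each component whose equation is violated, flip $z_v$ at the vertex nearest to the root. Different equations involve disjoint sets of bits, so the result is a uniformly random solution. Whether two vertices lie in the same component is an AND of coins. Together with Eq.~\eqref{eq:indicator}, this shows that all the flips can be computed in constant depth and polynomial size.

\end{document}
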